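\documentclass{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{notation}{Notation}
\DeclareMathOperator{\lev}{lev}
\newcommand{\eps}{\varepsilon}

\title{Counting integers with given digit sums in two bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By a theorem of Senge and Straus, only finitely many integers have digit sum at most $k$ in each of two multiplicatively independent bases. We prove that their number grows exponentially in $k$, and we determine the rate. In particular, $(4.862\ldots+o(1))^k$ integers have binary and ternary digit sums both equal to $k$.
\end{abstract}

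\section{Introduction and main result}

An integer with very few nonzero digits in one base is expected to have many in any unrelated base. Fix multiplicatively independent integers $p,q\ge2$. Let $s_p(n)$ and $s_q(n)$ be the digit sums of $n$, and let $K(n)$ be the total number of nonzero digits in the two expansions. Senge and Straus~\cite{SS} proved that the set
\begin{equation}\label{eq_set}
\{n\ge0: s_p(n)\le k,\ s_q(n)\le k\}
\end{equation}
is finite for every $k$. How large is it?

Stewart~\cite{St} used linear forms in logarithms to show that
\begin{equation}\label{eq_stewart}
K(n)\gg\frac{\log\log n}{\log\log\log n}
\end{equation}
for large $n$. One expects $K(n)\gg\log n$, which would confine~\eqref{eq_set} to an interval $[0,C^k]$. Stewart's inequality allows elements as large as $\exp(k^{Ck})$, and gives at once the bound $k^{O(k^2)}$ for their number. Other bounds come from the quantitative subspace theorem (Schlickewei~\cite{Sch}) and from general results on unit equations~\cite{AV,ESS}. None of them has the form $C^k$. The solution of Furstenberg's intersection conjecture by Shmerkin~\cite{Sh} and Wu~\cite{Wu} gives the predicted upper bound for the integers below $N$, up to a factor $N^{o(1)}$. This is of use only while $\log N$ is comparable to $k$.

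Lower bounds have been studied in connection with \emph{collisions}, the integers satisfying $s_p(n)=s_q(n)$. Drmota~\cite{Dr} proved a local limit theorem for $(s_p,s_q)$ near its mean. Following work in~\cite{DHLL,BST}, Spiegelhofer~\cite{Sp} showed that $s_2$ and $s_3$ have infinitely many collisions, and Jelinek~\cite{Je} extended this to all independent bases and all positive rational ratios. A theorem of Drmota and Spiegelhofer~\cite{DS} gives $\gg3^k/k$ solutions of $s_2(n)=s_3(n)=k$. Problem~4 in~\cite{Sp} asks for the asymptotic behaviour of this number, and of the number of solutions of
\begin{equation}\label{eq_equation}
2^{\mu_1}+\cdots+2^{\mu_k}=3^{\nu_1}+\cdots+3^{\nu_k}.
\end{equation}

We determine all these numbers up to a factor $e^{o(k)}$. Set
\[
\lambda_p(x)\coloneqq\log_p(1+x+\cdots+x^{p-1}),\qquad
\Gamma\coloneqq\{(x,y)\in(0,1)^2:\lambda_p(x)+\lambda_q(y)=1\},
\]
\[
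\Phi(k_1,k_2)\coloneqq\min_{(x,y)\in\Gamma}\bigl(k_1\log(1/x)+k_2\log(1/y)\bigr).
\]

\begin{theorem}\label{thm_main}
Let $p,q\ge2$ be multiplicatively independent, and let $k_1,k_2\to\infty$ with $k_1\asymp k_2$. Then
\[
\#\{n\ge0:s_p(n)\le k_1,\ s_q(n)\le k_2\}=\exp\bigl((1+o(1))\Phi(k_1,k_2)\bigr).
\]
If $p,q$ are coprime and $k_1\equiv k_2\bmod\gcd(p-1,q-1)$, the same formula holds for the number of $n$ with $s_p(n)=k_1$ and $s_q(n)=k_2$. In particular,
\[
\#\{n\ge0:s_2(n)=s_3(n)=k\}=(\gamma+o(1))^k,\qquad\gamma=e^{\Phi(1,1)}=4.862\ldots.
\]
\end{theorem}

\begin{theorem}\label{thm_equation}
The number of tuples $(\mu_1,\ldots,\mu_k,\nu_1,\ldots,\nu_k)$ of nonnegative integers satisfying~\eqref{eq_equation} is
\[
(k!)^2\Bigl(\frac4{\log2\,\log3}+o(1)\Bigr)^k.
\]
\end{theorem}

Both upper bounds come from a convergence criterion. Give each digit $d$ a weight $w_p(d)$ in base $p$ and $w_q(d)$ in base $q$, with $w_p(0)=w_q(0)=1$. Let $W(n)$ be the product of the weights of all digits of $n$ in both bases, and put
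\begin{equation}\label{eq_lambda}
\lambda\coloneqq\log_p\sum_dw_p(d)+\log_q\sum_dw_q(d).
\end{equation}
If the two expansions were independent, $W(n)$ would have average size $n^{\lambda-2}$.

\begin{theorem}\label{thm_series}
Suppose that all nonzero digits have weights in $(0,1)$. Then $\sum_{n\ge0}W(n)$ converges if $\lambda<1$ and diverges if $\lambda>1$.
\end{theorem}

The main obstacle is the possible existence of enormous integers with few digits in both bases. We cannot exclude such integers. We show instead that they are too few to change the threshold.

\begin{remarks}
For $(p,q)=(2,3)$ and $k_1=k_2$, the minimum defining $\Phi$ is attained near $(0.468,0.439)$.

Our results answer Problem~4 of~\cite{Sp} at the level of growth rates. They do not give a formula with a factor $1+o(1)$.

Proposition~\ref{prp_levels} below, with $n'=0$, also improves~\eqref{eq_stewart} for almost all lengths. For each $C$, all but $X^{o(1)}$ positive integers $t\le X$ have the property that \emph{every} $n\in(e^{t-1},e^t]$ satisfies $K(n)>C\log X$.
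\end{remarks}

\noindent\textbf{Plan of the paper.}
The convergence in Theorem~\ref{thm_series} is proved in three steps, Propositions~\ref{prp_levels}--\ref{prp_strong}. The lower bounds rest on Proposition~\ref{prp_lower}. We deduce the theorems in Section~\ref{sec_derive}, prove the propositions in Sections~\ref{sec_levels}--\ref{sec_lower}, and close with some questions.

\begin{notation}
A \emph{position} is a power $p^i$ or $q^j$ with integer exponent, where $p^0$ and $q^0$ count as different positions. Its \emph{level} is its natural logarithm. Integers have the digit zero at all negative levels. A \emph{window} is an interval $J=[\sigma,\tau)$ with integer endpoints. The \emph{pattern} of $n$ on $J$ is the list of its digits, in both bases, at the positions with level in $J$. The functions $W_J$ and $K_J$ are defined like $W$ and $K$, using only these digits. We write $\lev(x)=\lceil\log|x|\rceil$, with $\lev(0)=-\infty$. Implied constants may depend on the bases, the weights, and $\eps$.
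\end{notation}

\section{Proofs}

In Propositions~\ref{prp_weak} and~\ref{prp_strong} we assume that
\begin{equation}\label{eq_weights}
w_p(0)=w_q(0)=1,\qquad 0<w_p(d),w_q(d)\le1,\qquad\lambda\le1.
\end{equation}
For $\eps\ge0$ and a window $J=[\sigma,\tau)$ with $\sigma\ge0$, define
\[
Z_\eps(J)\coloneqq\sup_{\mathcal N}\sum_{n\in\mathcal N}W_J(n)e^{-\eps K_J(n)},
\qquad z_\eps(T)\coloneqq\sup_{|J|\le T}\log Z_\eps(J).
\]
Here $\mathcal N$ runs over the sets of nonnegative integers whose mutual distances lie in $[e^\sigma,e^\tau]$. Informally, $Z_\eps(J)$ counts, with weights, the ways of continuing given leading digits through $J$.

Two sparse continuations of the same leading digits have a sparse difference. Accordingly, we call two nonnegative integers $n,n'$ a \emph{$(k,T)$-pair at level $t$} if
\[
\lev(n-n')=t,\qquad K_{[t-T,t)}(n)\le k,\qquad K_{[t-T,t)}(n')\le k.
\]
The three steps are as follows.
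\begin{enumerate}
\item ``Few levels'': sparse pairs occur at only $e^{o(k)}$ levels.
\item ``Branching'': by recording where continuations separate, we improve the bound $z_0(T)=o(T)$, which follows from Shmerkin's theorem.
\item ``Superposition'': a sparse integer is determined by a small fraction of its nonzero digits. A sum of many sparse integers therefore almost determines the summands. Applying the second step to such sums gives a much better bound.
\end{enumerate}

\begin{proposition}\label{prp_levels}
Let $\eps>0$. For all integers $k\ge0$ and $T\ge1$, an interval of length $T$ contains $O(e^{\eps k})$ levels at which there is a $(k,T)$-pair. The implied constant depends only on $p,q,\eps$.
\end{proposition}

\begin{proposition}\label{prp_weak}
Assume~\eqref{eq_weights}. For every $\eps>0$ we have $z_\eps(T)\le\exp((\log T)^{o(1)})$ as $T\to\infty$.
\end{proposition}

\begin{proposition}\label{prp_strong}
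Assume~\eqref{eq_weights}. For every $\eps>0$ and all integers $R\ge2$ we have $\log Z_\eps([0,R))\ll(\log R)^{9/10}$.
\end{proposition}

The last bound is small enough to be absorbed by~\eqref{eq_stewart}. In the other direction we use the following statement. Integers with almost all digits restricted were constructed, for large bases, in~\cite{BC,CMS}; here we need their number.

\begin{proposition}\label{prp_lower}
Let $\mathcal A,\mathcal B$ be sets of digits in bases $p,q$, of sizes $p^\alpha,q^\beta$, and suppose that $h\coloneqq\alpha+\beta-1>0$. Let $\eps>0$ and let $L$ be large. Then at least $e^{(h-\eps)L}$ integers $n<e^L$ have their digits in $\mathcal A$ and $\mathcal B$, respectively, at all but $\eps L$ positions with level in $[0,L)$.
\end{proposition}

\subsection{Deriving the theorems from Propositions~\ref{prp_strong} and~\ref{prp_lower}}\label{sec_derive}

\begin{proof}[Proof of Theorem~\ref{thm_series}]
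Let $\lambda<1$. For small $\eps$, multiplying the weights of the nonzero digits by $e^{2\eps}$ preserves~\eqref{eq_weights}. Apply Proposition~\ref{prp_strong} to these larger weights, with $R=2^j$. Together with~\eqref{eq_stewart} it gives, for some $c>0$,
\[
\sum_{e^{R/2}\le n<e^R}W(n)\le\exp\bigl(O(j^{9/10})-c\eps j/\log j\bigr).
\]
This is summable in $j$.

For the converse, let $\pi_p,\pi_q$ be the probability vectors proportional to $w_p,w_q$, with entropies $\alpha\log p$ and $\beta\log q$. Suppose that $\alpha+\beta>1$. Apply Proposition~\ref{prp_lower} in bases $p^a,q^a$ to the strings of length $a$ whose digit frequencies are within $a^{-1/3}$ of $\pi_p,\pi_q$. Letting $a$ grow slowly with $L$, we obtain the following.
\begin{equation}\label{eq_typical}
\begin{minipage}{0.85\textwidth}
There are at least $e^{(\alpha+\beta-1-o(1))L}$ integers $n<e^L$ such that, in every window $J\subseteq[0,L)$, each base-$p$ digit $d$ occurs $\pi_p(d)|J|/\log p+o(L)$ times, and likewise in base $q$.
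\end{minipage}
\end{equation}
These integers satisfy $W(n)=e^{(\lambda-\alpha-\beta+o(1))L}$. Since $\alpha+\beta\ge\lambda$, divergence for $\lambda>1$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The function $\Phi$ is continuous and homogeneous, so we may assume that $k_1/k_2$ converges. Let $(x,y)\in\Gamma$ be a minimizer for the limiting ratio. The number of integers in question is at most
\[
\xi^{-k_1}\eta^{-k_2}\sum_n\xi^{s_p(n)}\eta^{s_q(n)}\qquad(0<\xi<x,\ 0<\eta<y).
\]
The series converges by Theorem~\ref{thm_series}, and the upper bound follows.

By the Lagrange condition there is $L$ with $k_1\sim x\lambda_p'(x)L$ and $k_2\sim y\lambda_q'(y)L$. For the weights $x^d,y^d$ we have $\alpha=\lambda_p(x)+x\lambda_p'(x)\log(1/x)$, and similarly for $\beta$. Hence $(\alpha+\beta-1)L\sim\Phi(k_1,k_2)$. The integers in~\eqref{eq_typical} have digit sums $(1+o(1))k_1$ and $(1+o(1))k_2$. Decreasing $L$ slightly proves the first assertion.

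Now let $p,q$ be coprime, and write $c_p=(p-1)/(2\log p)$. Drmota's local limit theorem~\cite[Theorem~4]{Dr} implies the following. For fixed $C$ and large $X$, every pair of integers $j_1\equiv j_2\bmod\gcd(p-1,q-1)$ with
\begin{equation}\label{eq_drmota}
|j_1-c_p\log X|,\ |j_2-c_q\log X|\le C\sqrt{\log X}
\end{equation}
equals $(s_p(m),s_q(m))$ for some $m<X$. We reach this range by imposing divisibility by powers of the bases, an idea from~\cite{Sp}.

Fix a small $\delta>0$. Put $\ell=\lfloor\delta k_1\rfloor$, $k_1'=k_1-\frac{19}{20}c_p\ell$ and $k_2'=k_2-\frac{19}{20}c_q\ell$. Choose the weights and $L$ as above for $(k_1',k_2')$, and apply~\eqref{eq_typical} with $L+\ell$ in place of $L$. We obtain $\exp(\Phi(k_1,k_2)-O(\ell))$ integers $n$, at mutual distances at least $2e^\ell$, whose digits at levels $\ge\ell$ have sums $k_1'+o(\ell)$ and $k_2'+o(\ell)$.

Each interval $[n,n+e^\ell)$ contains an interval $I$ of length $e^\ell/3$ on which the digits at levels $\ge\ell$ are constant. Their sums $k_1'',k_2''$ are still $k_1'+o(\ell)$ and $k_2'+o(\ell)$, since runs of maximal digits in $n$ have length $o(\ell)$. Choose an integer $a$ such that
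\[
k_1''+c_p\bigl(\tfrac{21}{20}\ell-a\log p\bigr)=k_1+O(1),
\]
and choose $b$ in the same way for $q$. Then $a\log p\sim b\log q\sim\ell/10$.

Let $n'$ be a uniformly random multiple of $p^aq^b$ in $I$. Each string of base-$p$ digits on the levels $[a\log p,\ell/2)$ has probability at most a constant times the uniform one, by coprimality. The same holds on $[\ell/2,\ell)$, because $p^aq^b<e^{\ell/2}$. The same statements hold in base $q$. By Chebyshev's inequality, there is $n'$ such that $j_1=k_1-s_p(n')$ and $j_2=k_2-s_q(n')$ satisfy~\eqref{eq_drmota} with $X=e^{\ell/20}$. They also satisfy the congruence condition. The resulting $m$ is smaller than $p^a$ and $q^b$, so $n'+m$ has digit sums $k_1,k_2$. It lies in $[n,n+2e^\ell)$, so different $n$ give different integers. Finally let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_equation}]
Let $0<x_2\le3/8$ and $0<x_3\le3/5$. For $p\in\{2,3\}$, give a finite multiset of powers of $p$ with multiplicities $m_i$ the weight $\prod_ix_p^{m_i}/m_i!$. The weight of a union is at most the product of the weights. The number of solutions of~\eqref{eq_equation} is
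\begin{equation}\label{eq_Vk}
(k!)^2(x_2x_3)^{-k}V_k,
\end{equation}
where $V_k$ is the total weight of the pairs of $k$-element multisets with nonnegative exponents and equal sums.

\emph{Upper bound.} Let $r_p(D)$ be the total weight of the multisets with sum $D$, negative exponents being allowed. A multiset with elements at most $p^a$ and sum at least $p^a$ has a submultiset with sum exactly $p^a$. So a multiset with sum $1$, other than $\{1\}$, splits into $p$ multisets with sum $1/p$. When its elements are labelled, it has at least $p!$ ordered splittings of this kind. Induction on the smallest permitted exponent gives $r_p(1)\le f$ whenever $x_p+f^p/p!\le f$. Thus $r_2(1)\le1/2$ and $r_3(1)\le2/3$.

The same splitting property shows that $r_p(D)\le(2/3)^{s_p(D)}$, and that $r_p(n)$ is at most the product of the values of $r_p$ at the base-$p^a$ digits of $n$. Separating the elements with negative exponents, whose sum is an integer $j$, we also get
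\[
\sum_{D<p^a}r_p(D)\le e^{ax_p}\sum_{j\ge0}(2/3)^j=3e^{ax_p}.
\]
If $x_p<\frac12\log p$ for $p=2,3$ and $a$ is large, Theorem~\ref{thm_series} in bases $2^a,3^a$ therefore shows that $V_k$ is bounded. By~\eqref{eq_Vk}, this proves the upper bound.

\emph{Lower bound.} Take $x_p=\frac12\log p$. Let $\rho_p(D)$ be the total weight of the multisets with sum $D$, with exponents in $[0,a)$, and with a number of elements within $a^{2/3}$ of $x_pa$. After division by $e^{ax_p}$, the weights describe independent Poisson multiplicities. Hence $\sum_{D<p^a}\rho_p(D)\gg p^{a/2}$. Comparison with the larger parameters $3/8$ and $3/5$ gives $\rho_p(D)\le e^{-ca}$ for some $c>0$. Ordering the values of $\rho_p$, we find a set $\mathcal A_p$ of base-$p^a$ digits on which $\rho_p\ge\vartheta_p$, where $|\mathcal A_p|\vartheta_p\gg p^{a/2}/a$ and $\vartheta_p\le e^{-ca}$.

Proposition~\ref{prp_lower} applies to $\mathcal A_2,\mathcal A_3$, with $h$ bounded away from zero. Represent the digits in $\mathcal A_p$ by the multisets just described, and the other digits by their base-$p$ expansions. Let $a$ grow slowly with $L$. We obtain pairs of multisets of total weight at least $e^{-o(L)}$, with $L/2+o(L)$ elements on each side and a common sum in $[e^{c'L},e^L)$, where $c'>0$. Choose $L=(2-o(1))k$ so that both sides have fewer than $k$ elements.

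If the ternary side has the wrong parity, add an element $1$ to both sides. Then, on each side, split the largest element into $p$ equal parts, split one of these parts again, and continue until there are $k$ elements. This takes $j=o(k)$ steps, while the largest exponent is $\gg k$. By the inequality of arithmetic and geometric means, the weight decreases by a factor at most $(Ck/j)^{3j}=e^{o(k)}$. The procedure is at most $k^{O(1)}$-to-one. Hence $V_k\ge e^{-o(k)}$.
\end{proof}

\subsection{The levels of sparse pairs --- proof of Proposition~\ref{prp_levels}}\label{sec_levels}

Let $H$ denote the usual multiplicative height. By multiplicative independence there is $c_1\in(0,1/2]$ such that
\begin{equation}\label{eq_height}
\log H(p^aq^b)\ge2c_1\max(|a|\log p,|b|\log q)\qquad(a,b\in\mathbb Z).
\end{equation}
We use Baker's theorem in the following form~\cite{BW}. If $\rho\ne0$ is rational, $H(\rho)\le e^g$ with $g\ge1$, and $|a|,|b|\le D$ with $D\ge2$, then
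\begin{equation}\label{eq_baker}
p^aq^b\rho=1\qquad\text{or}\qquad|p^aq^b\rho-1|\ge D^{-Cg},
\end{equation}
where $C=C(p,q)$. We also need a special case of Evertse's quantitative subspace theorem~\cite{Ev96}. Write $|\mathbf x|_v$ for the Euclidean norm if $v=\infty$, and for the $v$-adic maximum norm if $v$ is prime. Put $H(\mathbf x)=\prod_v|\mathbf x|_v$.

\begin{theorem*}
Let $\Sigma$ consist of $\infty$ and finitely many primes, and let $r\ge2$ and $0<\delta_0<1$. For $v\in\Sigma$ let $L_{1v},\ldots,L_{rv}$ be linear forms in $r$ variables with coefficients in $\{0,1\}$ and determinant $\pm1$. The vectors $\mathbf x\in\mathbb Q^r$ satisfying $H(\mathbf x)\ge\sqrt r$ and
\[
\prod_{v\in\Sigma}\prod_{i=1}^r\frac{|L_{iv}(\mathbf x)|_v}{|\mathbf x|_v}<H(\mathbf x)^{-r-\delta_0}
\]
lie in at most $(2^{60r^2}\delta_0^{-7r})^{|\Sigma|}$ proper linear subspaces.
\end{theorem*}

The next lemma is a variant of known inequalities for sums of $S$-units and of almost $S$-units~\cite{Ev84,CZ}. We need a bound for the number of exceptional scales; compare the use of the quantitative subspace theorem in~\cite{BE}.

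\begin{lemma}\label{lem_subspace}
Let $N\ge2$, $0<\Delta\le1/2$ and $\delta=c_2\Delta/N^2$, where $c_2=c_2(p,q)>0$ is small. For all powers of two $S$, with at most $(N/\Delta)^{O(N^2)}$ exceptions, the following holds.

Let $x_i=e_ip^{a_i}q^{b_i}$ for $1\le i\le r\le N$, where $e_i,a_i,b_i$ are integers, $|e_i|\le e^{\delta S}$ and $1\le p^{a_i},q^{b_i}\le e^{3S}$. Let $\mathcal C\subseteq\{1,\ldots,r\}$ satisfy
\[
\max(|a_i-a_j|\log p,\ |b_i-b_j|\log q)\ge\Delta S\qquad(i\in\mathcal C,\ j\notin\mathcal C).
\]
Then $\bigl|\sum_ix_i\bigr|\ge e^{-S/2}\bigl|\sum_{i\in\mathcal C}x_i\bigr|$.
\end{lemma}

\begin{proof}
We may assume that $S$ exceeds a large fixed power of $N/\Delta$. Let $\Sigma$ consist of $\infty$ and the primes dividing $pq$. Write $[x]=\prod_{v\in\Sigma}|x|_v$ and $\|\mathbf x\|=\prod_{v\in\Sigma}\max_i|x_i|_v$. A \emph{relation of size $s$} is an equation $\sum m_ix_i=0$ with integers $|m_i|\le e^{s\delta S}$, not all zero.

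We first show that, apart from the stated number of exceptional $S$, every vector $\mathbf x$ of $r\le N$ nonzero integers with
\begin{equation}\label{eq_small}
\max_i|x_i|\le e^{7S},\qquad[x_1+\cdots+x_r]\prod_i[x_i]\le e^{-c_1\Delta S}\|\mathbf x\|
\end{equation}
has a relation of size $1$. For $r=1$, condition~\eqref{eq_small} is impossible. For $r\ge2$, at each $v\in\Sigma$ take the coordinate forms, but replace a $v$-adically largest coordinate by the sum of all coordinates. Then the double product in Evertse's theorem is at most $e^{-c_1\Delta S}H(\mathbf x)^{-r}$, and $H(\mathbf x)\le e^{8S}$. So the theorem applies with $\delta_0=c_1\Delta/9$. Vectors of height below $\sqrt r$ trivially have a relation of size $1$. The others, for all $S$ together, lie in $(N/\Delta)^{O(N^2)}$ proper subspaces.

Suppose that one of these subspaces contains $r$ vectors without such a relation, belonging to scales whose successive ratios exceed $10N/\delta$. One of these vectors, of scale $S$, lies in the span of those of smaller scale. By Cramer's rule, this span satisfies a nontrivial equation with integer coefficients at most $N!\,e^{7\delta S/10}\le e^{\delta S}$, a contradiction. Each subspace therefore accounts for $O(N\log(N/\delta))$ exceptional scales, which proves the claim.

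Fix a nonexceptional $S$, and suppose that the lemma fails. Among the counterexamples satisfying the weaker bound $|e_i|\le e^{(4(N-r)+1)\delta S}$, choose one with $r$ minimal. All $x_i$ are nonzero, and both $\mathcal C$ and its complement are nonempty.

There is no relation of size $3$ supported in $\mathcal C$ or in its complement. Indeed, given such a relation with $m_j\ne0$, replace each $x_i$ by $(m_j-m_i)x_i$. Both sums in the lemma are multiplied by $m_j$, and one term disappears, contrary to minimality.

It follows that there is no relation of size $3$ with fewer than $r$ nonzero coefficients. For minimality, applied to the numbers $m_ix_i$, would show that their sum over $\mathcal C$ vanishes. Their sum over the complement would vanish too, giving a relation of the kind just excluded.

Now $[x_1+\cdots+x_r]\le Ne^{-S/2}\|\mathbf x\|$ and $\prod[x_i]\le e^{4N^2\delta S}$, so~\eqref{eq_small} holds. We obtain a relation of size $1$, in which all $m_i$ must be nonzero. Put $y_i=m_ix_i$. Then $y_1+\cdots+y_{r-1}=-y_r$ and $\prod_{i\le r}[y_i]\le e^{5N^2\delta S}$. For $i\in\mathcal C$ and $j\notin\mathcal C$, inequality~\eqref{eq_height} gives
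\[
N\|(y_1,\ldots,y_{r-1})\|\ge H(y_i/y_j)\ge e^{2c_1\Delta S-5N\delta S}.
\]
So $(y_1,\ldots,y_{r-1})$ satisfies~\eqref{eq_small}. This yields a relation of size $2$ among $x_1,\ldots,x_{r-1}$, a contradiction.
\end{proof}

Consider a $(k,T)$-pair $n,n'$ at level $t$. Subtract the base-$p$ expansions digit by digit, discard the levels below $t-T$, and merge the levels $\ge t$ into one term at the lowest such position. We obtain a sum $A$ of powers of $p$ with bounded integer coefficients. Define $B$ in the same way in base $q$. Together, $A$ and $B$ have at most $2k+2$ terms. The \emph{age} of a term is $t$ minus the level of its position. For $0\le g\le T$, let $A_g,B_g$ be the sums of the terms of age at most $g$. Then
\begin{equation}\label{eq_trunc}
A_g,\ B_g=(n-n')\bigl(1+O(e^{-g})\bigr).
\end{equation}
Moreover, $A_g$ is an integer of size $O(e^g)$ times the least power of $p$ that is $\ge e^{t-g}$, and similarly for $B_g$.

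Let $\mathcal L$ be the set of levels in Proposition~\ref{prp_levels}, and fix a pair for each of them. We may assume that $k$ is large. For levels $t>t'$ we denote the associated sums by $A,B$ and $A',B'$.

\medskip\noindent\emph{The diameter of $\mathcal L$.}
We use Stewart's gap argument. Let $D=t-t'$ be large, and put $\Lambda=C\log D$ with $C$ large. Suppose that $\Lambda\le g\le D/\Lambda$ and that neither pair has a term with age in $(g,\Lambda g]$. By~\eqref{eq_trunc},
\[
\frac{A_gB'_g}{B_gA'_g}=1+O(e^{-\Lambda g}).
\]
The left side is $p^aq^{-b}\rho$ with $a,b\asymp D$ and $\log H(\rho)\ll g$. It differs from $1$ by~\eqref{eq_height}, so we contradict~\eqref{eq_baker}. Taking $g=\Lambda,\Lambda^2,\ldots$, we find $\log D/\log\Lambda\ll k$. Hence the diameter of $\mathcal L$ is at most $k^{O(k)}$.

\medskip\noindent\emph{One scale.}
Put $\kappa=\lfloor(\log\log k)^2\rfloor$, and let $F$ be the power of two in $[\kappa^8,2\kappa^8)$. We use Lemma~\ref{lem_subspace} with $N=2(\kappa+1)^2$ and $\Delta=1/(10\kappa F)$, for which there are $k^{o(1)}$ exceptional scales. Call $t\in\mathcal L$ \emph{$h$-poor} if its pair has at most $\kappa$ terms with age in $(F^{h-2},F^h]$. We claim:
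\begin{equation}\label{eq_poor}
\begin{minipage}{0.85\textwidth}
If $h\ge3$ and $S=F^h\le T$ is not exceptional, no two $h$-poor levels satisfy $S/F<t-t'\le S$.
\end{minipage}
\end{equation}
Suppose otherwise. In each of $A_S,B_S,A'_S,B'_S$, merge the terms of age at most $S/F^2$ into one. Expanding the left side of
\begin{equation}\label{eq_cross}
A_SB'_S-A'_SB_S=O(e^{t+t'-S})
\end{equation}
gives at most $N$ terms $e_ip^{a_i}q^{b_i}$, with $|e_i|\le e^{3S/F^2}\le e^{\delta S}$. After division by a common factor, the exponents lie in the range required by the lemma.

There is $g\in[S/F^2,S/(3F)]$ such that neither $A$ nor $B'$ has a term with age in $(g,g+\Delta S]$. Let $\mathcal C$ index the terms of $A_gB'_g$. By the choice of $g$, they are separated from the other terms of $A_SB'_S$ as the lemma requires. They are also separated from the terms of $A'_SB_S$, whose powers of $p$ have level at most $t-S/F+O(1)$. Since $|A_gB'_g|\asymp e^{t+t'}$, the lemma contradicts~\eqref{eq_cross}.

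\medskip\noindent\emph{Counting.}
Assume that $|\mathcal L|\ge2$, and let $F^{h_0}$ be the largest power of $F$ not exceeding the diameter of $\mathcal L$. Then $h_0\ll k\log k$. Cover $\mathcal L$ by $F$ closed intervals of length $F^{h_0}$. We locate $t\in\mathcal L$ by passing from an interval of length $F^h$ to one of length $F^{h-1}$, for $h=h_0,\ldots,1$.

If $t$ is $h$-poor and~\eqref{eq_poor} applies, no choice is needed: take the interval starting at the least $h$-poor level in the present interval. Otherwise we name one of $F$ subintervals. Each term lies in at most two of the ranges of ages, so the second case occurs at most $5k/\kappa$ times. Therefore
\[
|\mathcal L|\le2F\sum_{j\le5k/\kappa}\binom{h_0}jF^j
\le\exp\Bigl(O\Bigl(\frac k\kappa\log(F\kappa\log k)\Bigr)\Bigr)=e^{o(k)}.\tag*{\qedsymbol}
\]

\subsection{A first bound for $z_\eps(T)$ --- proof of Proposition~\ref{prp_weak}}\label{sec_weak}

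We start from a consequence of Shmerkin's theorem, which we shall use again in Section~\ref{sec_lower}.

\begin{lemma}\label{lem_shmerkin}
Let $w_p,w_q$ be nonnegative digit weights, each with maximum $1$ and positive on at least two digits. Define $\lambda$ by~\eqref{eq_lambda}. For a window $J=[\sigma,\tau)$ and a real number $y$, consider the assignments of digits to the positions in $J$ whose values $X$ in base $p$ and $X'$ in base $q$ satisfy $|X-X'-y|\le e^\sigma$. Their total weight is at most
\[
\exp\bigl((\max(\lambda-1,0)+o(1))|J|\bigr)
\]
as $|J|\to\infty$, uniformly in $\sigma$ and $y$.
\end{lemma}

\begin{proof}
Let $\xi_p,\xi_q\in[0,1]$ be independent random numbers with independent digits, distributed in proportion to $w_p,w_q$. By~\cite[Theorems~1.11 and~7.2]{Sh}, for each $r>1$ the $L^r$ dimension of the law of $\xi_p-\theta\xi_q$ is the minimum of $1$ and the sum of the $L^r$ dimensions of $\xi_p$ and $\xi_q$. The limit defining this dimension is uniform for $\theta$ in a compact subset of $(0,\infty)$. Since the weights are at most $1$, the sum of the two dimensions is at least $\lambda$. Letting $r\to\infty$, we see that an interval of length $\delta$ has probability at most $\delta^{\min(\lambda,1)-o(1)}$. The total weight in question is at most $O(e^{\lambda|J|})$ times the probability of an interval of length $O(e^{-|J|})$.
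\end{proof}

On an interval of length $e^\tau$, the digits at levels $\ge\tau$ take $O(1)$ values. Together with the pattern on $J$, they determine an integer up to $O(e^\sigma)$. Under~\eqref{eq_weights}, the lemma therefore gives
\begin{equation}\label{eq_start}
z_\eps(T)\le z_0(T)=o(T).
\end{equation}

Let $T$ be large, and put $\ell=\lceil C\log T\rceil$ with $C$ large. For $1\le m\le\ell/2$, we claim that an interval of length $T$ contains at most
\begin{equation}\label{eq_Q}
Q=\exp\bigl(O(m\log(\ell/m))\bigr)
\end{equation}
levels of $(m,\ell)$-pairs. As in~\cite{La}, we count the possible leading digits. Let $u_t,v_t$ be the least powers of $p,q$ that are $\ge e^t$. The pair $(A/u_t,B/v_t)$ takes at most $\exp(O(m\log(\ell/m)))$ values. If two levels $t,t'$ give the same value, then~\eqref{eq_trunc} shows that $u_tv_{t'}/(v_tu_{t'})=1+O(e^{-\ell})$. By~\eqref{eq_baker}, this forces $u_t=u_{t'}$, so $t-t'=O(1)$. The claim follows.

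Now take a window $J=[\sigma,\tau)$ of length at most $T$, and a set $\mathcal N$ as in the definition of $Z_{2\eps}(J)$. To each $n\in\mathcal N$ we attach levels $\sigma=t_0<t_1<\cdots<t_b$. Given $t_{i-1}$, let $t_i$ be the least $t\in[t_{i-1}+\ell,\tau]$ for which some integer $n'\ge0$ satisfies
\[
\lev(n-n')=t,\qquad K_{[t_{i-1},t)}(n')\le K_{[t_{i-1},t)}(n).
\]
Stop if there is no such $t$. Put $t_{b+1}=\tau+1$, and $k_i=K_{[t_{i-1},t_i)}(n)$ for $1\le i\le b$.

Consider the elements of $\mathcal N$ with a given sequence $(t_i,k_i)$. No two of them have a difference of level $t\in[t_i+\ell,t_{i+1})$: the one with at least as many nonzero digits in $[t_i,t)$ would have had $t_{i+1}\le t$. Thus a subset of diameter at most $e^{t_{i+1}-1}$ has diameter at most $e^{\min(t_i+\ell,\tau)}$. Cut such a subset into intervals of length $e^{t_i-1}$. Any system of representatives of these intervals is a union of four $e^{t_i}$-separated sets. Its total weight on $J_i=[t_i,t_i+\ell)\cap J$ is therefore at most $4Z_\eps(J_i)$. Induction on $i$ shows that the elements with the given sequence satisfy
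\[
\sum W_J(n)e^{-\eps K_J(n)}\le X_0^{b+1},\qquad X_0\coloneqq4e^{z_\eps(\ell)}.
\]
Here the weights outside the windows $J_i$ have been bounded by $1$.

It remains to sum over the sequences. Fix $t_{i-1}$ and $k_i$. If $S\le t_i-t_{i-1}<2S$, then $t_i$ is the level of a $(k_i,S)$-pair. Proposition~\ref{prp_levels}, applied for each power of two $S\le T$, leaves $O(\ell e^{\eps k_i/4})$ choices for $t_i$. Hence, for given $t_{i-1}$,
\[
\sum_{t_i,k_i}e^{-\eps k_i/2}\le C_\eps\ell.
\]
Put $X_1=2C_\eps\ell X_0$ and $m=\lceil(2/\eps)\log X_1\rceil$. By~\eqref{eq_start}, $m=o(\ell)$. If $k_i\le m$, then $t_i$ is the level of an $(m,\ell)$-pair, so this happens for at most $Q$ indices. Consequently $e^{-\eps\sum k_i/2}\le X_1^{Q-b}$. Since $\sum k_i\le K_J(n)$, we obtain
\[
Z_{2\eps}(J)\le\sum_{b\ge0}X_0^{b+1}(C_\eps\ell)^bX_1^{Q-b}\le X_1^{Q+1}.
\]
In view of~\eqref{eq_Q}, we have proved
\begin{equation}\label{eq_step}
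z_{2\eps}(T)\le\exp\bigl(O(m\log(\ell/m))\bigr),\qquad m\ll z_\eps(\ell)+\log\ell.
\end{equation}
As $m=o(\ell)$, this gives $z_{2\eps}(T)\le T^{o(1)}$ for every $\eps>0$. We may then apply~\eqref{eq_step} again, with $m\le\ell^{o(1)}$, and obtain the proposition.\qed

\subsection{Sums of sparse integers --- proof of Proposition~\ref{prp_strong}}\label{sec_strong}

Let $R$ be large. In this section we write
\[
L=\log R,\qquad\Lambda=\lceil CL\rceil,\qquad G=\lceil\exp(L^{4/5})\rceil,\qquad R_1=2\lceil\exp(L^{9/10})\rceil,
\]
where $C$ is a large constant, and $c=\lceil\log\max(p,q)\rceil$. The next lemma is Stewart's gap principle, applied to a difference.

\begin{lemma}\label{lem_gap}
Let $g\ge1$ and $t$ be integers with $\Lambda g\le t\le R$. If $\lev(n-n')\le t$ and $n,n'$ have the same pattern on $[t-\Lambda g,t-g)$, then $\lev(n-n')\le t-\Lambda g+c$.
\end{lemma}

\begin{proof}
Let $u,v$ be the least powers of $p,q$ that are $\ge e^{t-g}$. There are integers $a,b=O(e^g)$ such that $au$ and $bv$ are both within $e^{t-\Lambda g+c}$ of $n-n'$. If $ab=0$, we are done. Otherwise $au/(bv)=1+O(e^{-(\Lambda-1)g})$. This quotient differs from $1$ by~\eqref{eq_height}, since $\log u\ge(\Lambda-1)g$. We obtain a contradiction to~\eqref{eq_baker}.
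\end{proof}

Fix an interval $I$ of length $e^R$. We shall divide its nonnegative integers into classes. Each class has a cutting level $\sigma\in[R_1/2,R_1]$, and we estimate its weight above that level.

The first class consists of the $n$ with $K_{[R_1/2,R)}(n)>\exp(L^{1/10})$, and has $\sigma=R_1/2$. Cut $I$ into intervals of length $e^\sigma$, and choose in each an element of the class maximizing $W_Je^{-4\eps K_J}$, where $J=[\sigma,R)$. By Proposition~\ref{prp_weak}, the sum of these maxima is at most
\begin{equation}\label{eq_first}
2\exp\bigl(z_\eps(R)-3\eps\exp(L^{1/10})\bigr)\le1.
\end{equation}
From now on we consider the remaining integers.

\medskip\noindent\emph{A short record.}
Call a level $t$ \emph{crowded} for $n$ if $K_{[t-G,t)}(n)\ge L^{3/4}$. If $\lev(n-n')=t\in[R_1,R]$, then Lemma~\ref{lem_gap} shows that $n,n'$ differ in every window $[t-\Lambda^{j+1},t-\Lambda^j)$ with $\Lambda^{j+1}\le G$. There are more than $2L^{3/4}$ such windows. So
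\begin{equation}\label{eq_crowded}
t\text{ is crowded for }n\text{ or for }n'.
\end{equation}

Given $n$, put $\tau_0=R$. If $[R_1,\tau_{i-1}]$ contains a crowded integer level, let $t_i$ be the largest one. Choose the least $g_i$ of the form $G\Lambda^j$, with $0\le j\le L^{4/5}$, such that
\begin{equation}\label{eq_thin}
K_{[t_i-\Lambda g_i,\,t_i-g_i)}(n)\le L^{-1/2}K_{[t_i-g_i,\,t_i)}(n),
\end{equation}
and set $\tau_i=t_i-\Lambda g_i+c$. All candidate windows lie in $[R_1/2,R)$. A suitable $g_i$ exists, since otherwise $n$ would have at least $(1+L^{-1/2})^{L^{4/5}}>\exp(L^{1/10})$ nonzero digits there. When the procedure stops, after $b\ge0$ steps, put $\sigma=\min(\tau_b,R_1)-c$.

The \emph{record} of $n$ consists of the numbers $t_i,g_i$ and the patterns on the windows $[t_i-\Lambda g_i,t_i-g_i)$. We claim that two integers in $I$ with the same record satisfy
\begin{equation}\label{eq_record}
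\lev(n-n')\le\sigma+c.
\end{equation}
Suppose that the level of their difference is at most $\tau_{i-1}$. By~\eqref{eq_crowded} it is at most $t_i$, and then by Lemma~\ref{lem_gap} it is at most $\tau_i$. By induction it is at most $\tau_b$, and one more use of~\eqref{eq_crowded} shows that it is less than $R_1$.

We form a class for each value of $\sigma$ and of $K=K_J(n)$, where $J=[\sigma,R)$. The windows $[t_i-g_i,t_i)$ are disjoint subsets of $J$. Hence $b\le L^{-3/4}K$, and by~\eqref{eq_thin} the record contains at most $L^{-1/2}K$ nonzero digits, all in $J$. Moreover, either $t_i=\tau_{i-1}$, or $n$ has a nonzero digit with level in $[t_i-G,t_i-G+1)$, by maximality of $t_i$. So, if all nonzero digits of $n$ in $J$ are known to lie in a set $\mathcal U$ of positions, the number of possible records is at most
\begin{equation}\label{eq_records}
\bigl(L(|\mathcal U|+1)\bigr)^{O(L^{-1/2}K+1)}.
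\end{equation}

Fix a class. For each record occurring in it, choose an integer with maximal $W_J$. Call the resulting set $\mathcal N$, and put $Z=\sum_{n\in\mathcal N}W_J(n)$. We shall prove
\begin{equation}\label{eq_goal}
\log Z\le3\eps K+O(L^{1/10}).
\end{equation}
We may assume that $K\ge1$. Taking for $\mathcal U$ all positions in $J$ would lose far too much. Instead we use a form of the tensor power trick, in which a sum of many elements of $\mathcal N$ supplies a small set $\mathcal U$.

\medskip\noindent\emph{The weight of a sum.}
Choose $n_1,\ldots,n_m\in\mathcal N$ independently, with probabilities $W_J(n)/Z$, and put $N=n_1+\cdots+n_m$. For a position $u$ in $J$, let $\pi_u$ be the probability that $n_1$ has a nonzero digit there. Let $m_u$ be the number of summands that have one, and set $Y=\sum_{m_u\ge2}\log m_u$. Then $\sum\pi_u=K$, and
\[
\mathbb EY\le\sum_u\min\bigl((m\pi_u)^2,\log(1+m\pi_u)\bigr).
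\]
If we divide the term for $u$ by $m$ and sum over all powers of two $m$, we get $O(\pi_u)$. Thus there is a power of two
\[
\exp(L^{1/10})\le m\le\exp(2L^{1/10})
\]
with $\mathbb EY\ll mKL^{-1/10}$. Fix this $m$, and keep the tuples with $Y\le2\,\mathbb EY$. Their total weight $\sum\prod_iW_J(n_i)$ is at least $Z^m/2$.

Adding a single digit to a number gives new nonzero values to at most two digits; any other digit that changes becomes zero. It therefore decreases the weight by at most a constant factor. It also increases the number of nonzero digits by at most one. In each base, we build the pattern of $N$ on $J$ by starting with the digits at the positions where $m_u=1$. We then add the column totals with $m_u\ge2$, each of which has $O(\log m_u)$ digits. Finally we add the carry from below $J$, which is less than $m$. This gives
\begin{equation}\label{eq_sumweight}
W_J(N)\ge e^{-O(Y+\log m)}\prod_iW_J(n_i).
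\end{equation}
Adding all digits one at a time instead, we see that $K_J(N)\le mK+O(\log m)\le2mK$.

\medskip\noindent\emph{Recovering the summands.}
In each base, the carries out of the positions in $J$ have sum at most $2mK$. Suppose that a summand has a nonzero digit at $u$, and that $N$ has a run of zeros going upwards from $u$. Then there is a carry out of every position of that run. Hence $u$ lies at most $2mK$ positions below a nonzero digit of $N$ in $J$, or below the top of $J$. The pattern of $N$ on $J$ thus determines a set $\mathcal U$ of $O(m^2K^2)$ positions containing the nonzero digits of all summands in $J$. By~\eqref{eq_records}, a given pattern arises from at most
\begin{equation}\label{eq_tuples}
\exp\bigl(O(m(L^{-2/5}K+L^{1/10}))\bigr)
\end{equation}
tuples.

The sums $N$ lie in an interval of length $me^R$, and an interval of length $e^\sigma$ shows $O(1)$ patterns on $J$. So the sum of $W_Je^{-\eps K_J}$ over the patterns of the sums is $O(me^{z_\eps(R)})$. Combining this with~\eqref{eq_sumweight} and~\eqref{eq_tuples}, we obtain
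\[
m\log Z\le z_\eps(R)+2\eps mK+O\bigl(mKL^{-1/10}+mL^{1/10}\bigr).
\]
Proposition~\ref{prp_weak} gives $z_\eps(R)\le m$, and~\eqref{eq_goal} follows.

\medskip\noindent\emph{Conclusion.}
For each class, cut $I$ into intervals of length $e^\sigma$. By~\eqref{eq_record}, each record occurs in $O(1)$ of them. Within one interval, the digits below $\sigma$ contribute at most $Z_{4\eps}([0,\sigma))$. Summing over the classes, and using~\eqref{eq_first} and~\eqref{eq_goal}, we get
\[
Z_{4\eps}([0,R))\le R_1e^{O(L^{1/10})}\max_{\sigma\le R_1}Z_{4\eps}([0,\sigma)).
\]
Since $\log R_1\sim(\log R)^{9/10}$, induction on $R$ completes the proof.\qed

\subsection{Many integers with prescribed digits --- proof of Proposition~\ref{prp_lower}}\label{sec_lower}

We choose the digits at random from the top, in blocks, and drop the restrictions in any block where too few continuations exist. Lemma~\ref{lem_shmerkin} will show that this is rarely necessary.

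Let $\eta>0$ be small, fix an integer $F$ with $(1-1/F)(\alpha+\beta)\ge1$, and put $\eta'=\eta/(200F^2)$. A random choice shows that $\{0,\ldots,p-1\}$ is covered by $O(p^{1-\alpha}\log p)$ integer translates of $\mathcal A$, with an absolute implied constant. Replacing the bases by large powers, and the digit sets by sets of strings, we may assume that $p^{1-\alpha+\eta'}$ translates suffice, and likewise for $\mathcal B$.

Let $a$ be a large integer; implied constants will not depend on $a$. Put $E=p^{\lfloor(1-\eta)a\rfloor}$ and $H=p^a/E$. We construct integers below $N=p^{aM}$, where $M\to\infty$. For the block with index $i\in\{0,\ldots,M-1\}$, let $u=p^{ai}$ and $U=uE$. Let $v,V$ be the least powers of $q$ with $v\ge8u$ and $V\ge U$. The \emph{restricted positions} of the block are the powers of $p$ in $[u,U)$ and the powers of $q$ in $[v,V)$.

A \emph{parent} is an interval $[jUH,(j+1)UH)$. Its \emph{children} are the $EH$ intervals of length $u$ into which it divides. A child is \emph{admissible} if all its elements have digits in $\mathcal A$ and $\mathcal B$ at the restricted positions. A parent is \emph{bad} if it has fewer than $c_3HE^h$ admissible children, where $c_3>0$ is a small constant.

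\begin{lemma}\label{lem_bad}
For large $M$, all but $O(MH^{-1/2})$ blocks are \emph{regular}, in the sense that the integers in their bad parents show $O(E^2H^{-1/2})$ patterns on the restricted positions.
\end{lemma}

\begin{proof}
We average over the ratio of the scales, as in the proof of Marstrand's projection theorem; compare~\cite{PS}. Let $f(s)$ indicate that $Us$ has digits in $\mathcal A$ at the restricted powers of $p$. Let $g(s)$ indicate that $Vs$ has digits in $\mathcal B$ at the restricted powers of $q$, and that the fractional part of $Vs/v$ lies in $[3/8,5/8]$. Normalize these $1$-periodic functions to have mean $1$. Their nonzero values are then $\asymp E^{1-\alpha}$ and $\asymp E^{1-\beta}$. They give mass $O(r^\alpha)$ and $O(r^\beta)$, respectively, to intervals of length $r\le1$.

Put $H'=\lfloor H/2\rfloor$, $\rho=f\mathbf 1_{[0,H']}/H'$ and $\theta=U/V\in(1/q,1]$. The periodic function
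\[
\Psi(y)=\int\rho(s)g(y+\theta s)\,ds
\]
has mean $1$ and variance $\sum_{m\ne0}|\hat g(m)|^2|\hat\rho(m\theta)|^2$. For $X\ge1$, the bounds on masses and Plancherel's theorem give
\[
\sum_{|m|\le X}|\hat g(m)|^2\ll X^{1-\beta},\qquad
\int_{-X}^X|\hat\rho(\xi)|^2\,d\xi\ll X^{1-\alpha}/H.
\]
Since $\alpha+\beta>1$, the integral of the variance over $\theta\in[1/q,1]$ is
\[
\ll H^{-1}\sum_{m\ne0}|\hat g(m)|^2|m|^{-\alpha}\ll H^{-1}.
\]
The variance is continuous in $\theta$, and only $O(1)$ functions $g$ occur. As $i$ varies, $\log\theta$ is equidistributed modulo $\log q$. So for all but $O(MH^{-1/2})$ blocks, the set $\mathcal Y=\{y\bmod1:\Psi(y)\le1/2\}$ has measure $O(H^{-1/2})$.

Let $n$ lie in a bad parent, and put $x=U\lfloor n/U\rfloor$. For $x'=x$ or $x'=x-H'U$, the interval $[x',x'+H'U)$ lies in the same parent. Suppose that $|y-x'/V|\le v/(8V)$. Whenever the integrand defining $\Psi(y)$ is nonzero, the child containing $x'+Us$ is admissible. Hence $\Psi(y)\ll c_3$, and $y\in\mathcal Y$ if $c_3$ is small. It follows that $x'/V\bmod1$ lies in one of $O(E|\mathcal Y|)$ intervals of length $1/E$. This interval and $\lfloor n/u\rfloor\bmod E$ determine the pattern of $n$ up to $O(1)$ possibilities.
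\end{proof}

Start from $[0,N)$ and run through the blocks $i=M-1,\ldots,0$. In a bad parent, choose a child uniformly at random. In any other parent, choose an admissible child uniformly at random. This produces a random integer $n$. Let $\mathcal I(n)$ be the set of blocks in which its parent was bad. An integer with $\mathcal I(n)=\mathcal I$ has probability at most
\begin{equation}\label{eq_prob}
e^{O(M)}/D_{\mathcal I},\qquad D_{\mathcal I}\coloneqq(HE^h)^{M-|\mathcal I|}(HE)^{|\mathcal I|}\ge N^h.
\end{equation}

Fix $\mathcal I$ with $|\mathcal I|\ge\eta M$. We count the possible outcomes with $\mathcal I(n)=\mathcal I$. For large $a$, at least half of the blocks in $\mathcal I$ are regular. Let $a_1$ be at least twice the number of restricted positions in any block. In each base, \emph{freeze} $a_1$ consecutive positions out of every $Fa_1$, periodically. If the two offsets are random, all restricted positions of a given block are frozen with probability at least $1/(4F^2)$. Choose offsets for which this holds for at least $|\mathcal I|/(8F^2)$ regular blocks in $\mathcal I$.

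In base $p$, write $n=X+X_0$ by splitting each digit as follows. At a frozen position, the digit goes to $X_0$. At an unfrozen restricted position of a block outside $\mathcal I$, it goes to $X$. At every other position, write it as an element of $\mathcal A$, which goes to $X$, plus one of the $p^{1-\alpha+\eta'}$ shifts, which goes to $X_0$. In base $q$, write $n=X'+X_0'$ in the same way.

The numbers $X,X'$ have their digits in fixed sets in the bases $p^{Fa_1},q^{Fa_1}$. For the indicator weights of these sets, $\lambda=(1-1/F)(\alpha+\beta)\ge1$. Given $X_0,X_0'$, Lemma~\ref{lem_shmerkin} shows that a proportion at most $N^{-1+o(1)}$ of all pairs $(X,X')$ satisfy $X+X_0=X'+X_0'$.

It remains to count all quadruples $(X,X_0,X',X_0')$. A restricted position of a block outside $\mathcal I$ contributes a factor $p^\alpha$ or $q^\beta$. Any other position contributes at most $p^{1+\eta'}$ or $q^{1+\eta'}$. Each frozen regular block in $\mathcal I$ saves a further factor $O(H^{-1/2})$, by Lemma~\ref{lem_bad}. The number of outcomes is therefore at most
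\[
e^{O(M)}D_{\mathcal I}\,H^{2\eta'M}(HE)^{2\eta'|\mathcal I|}H^{-|\mathcal I|/(16F^2)}
\le e^{O(M)}D_{\mathcal I}\,N^{-\eta^2/(32F^2)},
\]
where we used $p^{\eta a}\le H\le p^{2\eta a}$.

Multiply by~\eqref{eq_prob} and sum over the at most $2^M$ sets $\mathcal I$. If $a$ is large enough, the probability that $|\mathcal I(n)|\ge\eta M$ tends to zero. By~\eqref{eq_prob} again, there are at least $N^he^{-O(M)}$ outcomes with $|\mathcal I(n)|<\eta M$. Their digits lie in $\mathcal A$ and $\mathcal B$ outside $O(M)$ intervals of levels, of total length at most $3\eta\log N+O(M)$. Taking $\eta$ small, then $a$ large, and then $M$ maximal with $N\le e^L$, we obtain the proposition.\qed

\section{Open problems}
\begin{enumerate}
\item Determine the factors $e^{o(k)}$ in Theorems~\ref{thm_main} and~\ref{thm_equation}. Is the number of solutions of $s_2(n)=s_3(n)=k$ asymptotic to $C\gamma^k/\sqrt k$, with $C$ depending on the parity of $k$?
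\item Prove that, for some constant $C$, all but a proportion $o(1)$ of the elements of~\eqref{eq_set} are smaller than $C^k$.
\item Extend Theorems~\ref{thm_main} and~\ref{thm_series} to three or more bases.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AV} F.~Amoroso and E.~Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. 150 (2009), 407--442.
\bibitem{BW} A.~Baker and G.~W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. 442 (1993), 19--62.
\bibitem{BC} T.~F. Bloom and E.~Croot, \emph{Integers with small digits in multiple bases}, arXiv:2509.02835.
\bibitem{BST} R.~de la Bret\`eche, T.~Stoll, and G.~Tenenbaum, \emph{Somme des chiffres et changement de base}, Ann. Inst. Fourier 69 (2019), 2507--2518.
\bibitem{BE} Y.~Bugeaud and J.-H. Evertse, \emph{On two notions of complexity of algebraic numbers}, Acta Arith. 133 (2008), 221--250.
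\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{Applications of Diophantine approximation to integral points and transcendence}, Cambridge University Press, 2018.
\bibitem{CMS} E.~Croot, H.~Mousavi, and M.~Schmidt, \emph{On a conjecture of Graham on the $p$-divisibility of central binomial coefficients}, Mathematika 70 (2024).
\bibitem{DHLL} J.-M. Deshouillers, L.~Habsieger, S.~Laishram, and B.~Landreau, \emph{Sums of the digits in bases $2$ and $3$}, in Number theory --- Diophantine problems, uniform distribution and applications, Springer, 2017, 211--217.
\bibitem{Dr} M.~Drmota, \emph{The joint distribution of $q$-additive functions}, Acta Arith. 100 (2001), 17--39.
\bibitem{DS} M.~Drmota and L.~Spiegelhofer, \emph{The joint distribution of binary and ternary digit sums}, arXiv:2501.00850.
\bibitem{Ev84} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. 53 (1984), 225--244.
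\bibitem{Ev96} J.-H. Evertse, \emph{An improvement of the quantitative subspace theorem}, Compositio Math. 101 (1996), 225--311.
\bibitem{ESS} J.-H. Evertse, H.~P. Schlickewei, and W.~M. Schmidt, \emph{Linear equations in variables which lie in a multiplicative group}, Ann. of Math. 155 (2002), 807--836.
\bibitem{Je} P.~Jelinek, \emph{Ratio of sum of digits functions in two bases}, arXiv:2608.14241.
\bibitem{La} J.~C. Lagarias, \emph{Ternary expansions of powers of $2$}, J. London Math. Soc. 79 (2009), 562--588.
\bibitem{PS} Y.~Peres and P.~Shmerkin, \emph{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems 29 (2009), 201--221.
\bibitem{Sch} H.~P. Schlickewei, \emph{Linear equations in integers with bounded sum of digits}, J. Number Theory 35 (1990), 335--344.
\bibitem{SS} H.~G. Senge and E.~G. Straus, \emph{PV-numbers and sets of multiplicity}, Period. Math. Hungar. 3 (1973), 93--100.
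\bibitem{Sh} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.
\bibitem{Sp} L.~Spiegelhofer, \emph{Collisions of digit sums in bases $2$ and $3$}, Israel J. Math. 258 (2023), 475--502.
\bibitem{St} C.~L. Stewart, \emph{On the representation of an integer in two different bases}, J. Reine Angew. Math. 319 (1980), 63--72.
\bibitem{Wu} M.~Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. 189 (2019), 707--751.
\end{thebibliography}

\end{document}
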